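# The Chern number is stable under interactions without symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that two-dimensional free-fermion states with different Chern numbers lie in different phases, even when arbitrary interactions are allowed and no symmetry is imposed. This was previously known only modulo 48. The proof rests on a matching condition for central charges, obtained from the endpoint term of the Virasoro cocycle. The same condition disproves the Douglas–Henriques periodicity conjecture for the free fermion net. It also shows that dualizable defects preserve the central charge, and that the $E_8$ quantum cellular automaton has infinite order.

## 1. Introduction

### The problem

Gapped free-fermion systems in the plane are classified by an integer Chern number $\nu$. When charge is conserved, the Hall conductance shows that $\nu$ survives interactions. Kitaev [Ki] argued that it should survive with no symmetry at all, because $\nu/2$ is the chiral central charge.

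To my knowledge, the best rigorous result is due to Sopenko [So1]: **$\nu$ modulo 48 is an invariant of the interacting phase.** His refined index [So2] is constructed for bosons, and its relation to the central charge is conjectural. So it has remained open whether, for example, 24 copies of the basic Chern insulator can be disentangled by interactions that do not conserve charge.

A *lattice system* is a countable set $\Lambda$ of fermion modes with positions in $\mathbb C$, with a uniformly bounded number of modes in each unit disc. Its observable algebra is $\mathfrak A=\mathrm{CAR}(\ell^2\Lambda)$. Choose an origin that is not a site, and let $z$ be multiplication by $x/|x|$. For an arc $J\subset S^1$, let $\mathfrak A_J$ be generated by the modes with $x/|x|\in J$. Write $J^\delta$ for the closed $\delta$-neighbourhood of $J$.

A *free-fermion state* is a pure quasi-free state whose two-point function decays faster than every power of the distance. Superconductors are included, and translation invariance is not assumed. The two-point function of the Majorana modes is a projection $P$. The Chern number is the Fredholm index
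$$\nu=\operatorname{ind}\big(PzP|_{\operatorname{ran}P}\big),$$
up to a sign convention; see [ASS] and [Ki, App. C].

We use the notion of phase in [So1, §2.4]. It allows ancillas and identifies states connected by the spectral flow along a path of gapped interacting Hamiltonians (see also [NO, Og]). We need only one immediate consequence of that definition. If $\omega$ and $\omega'$ are in the same phase, then:

> $(*)$ For every $\delta>0$, after stacking both states with products of even pure on-site states, there is a graded isomorphism $\alpha$ of the observable algebras such that $\alpha(\mathfrak A_J)\subset\mathfrak A_{J^\delta}$ for all arcs $J$, and $\omega\circ\alpha$ is unitarily equivalent to $\omega'$.

**Theorem A.** *Free-fermion states satisfying $(*)$ have equal Chern numbers. In particular, every free-fermion state with $\nu\ne0$ has infinite order in the group of two-dimensional fermionic invertible phases.*

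### Three further results

Let $\mathrm{Fer}(n)$ be the conformal net of $n$ real chiral fermions. Motivated by the periodicity of topological modular forms, Douglas and Henriques [DH, §6] conjectured that $\mathrm{Fer}(n)$ and $\mathrm{Fer}(n+576)$ are equivalent in the 3-category of conformal nets. They proved that any period is divisible by 24.

**Theorem B.** *For no $n\geq1$ is $\mathrm{Fer}(n)$ equivalent to the trivial net. Hence the periodicity conjecture is false, for 576 and for every other period.*

The next theorem also covers non-invertible defects. Finite defects are the fully dualizable ones [BDH5].

**Theorem C.** *If there is a nonzero finite defect between two completely rational conformal nets, their central charges are equal.*

Jones, Sopenko and Thorngren [JST] study lattices with infinite-dimensional sites, and identify a Brauer group $\mathrm{Br}(\mathbb Z)$ with the group $\mathrm{QCA}(\mathbb Z^2)$ of quantum cellular automata. They show that the Majorana net is nontrivial, as are holomorphic nets whose central charge is not divisible by 3. They announce the case of arbitrary nonzero central charge as future work. We prove it, without assuming holomorphicity.

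**Theorem D.** *A strongly additive conformal net with $c>0$ is not stably bounded-spread isomorphic to a tensor product of type I factors. In particular, the $E_8$ class has infinite order in $\mathrm{Br}(\mathbb Z)\cong\mathrm{QCA}(\mathbb Z^2)$.*

We do not claim that free fermions exhaust the fermionic invertible phases, or that $E_8$ generates $\mathrm{Br}(\mathbb Z)$.

### The method and its sources

The method has a parallel in Shah's bicoloured loop groups [Sh, §3.2]. He cuts the circle, puts different theories on the two arcs, and ties their endpoint values to a common matching datum. On each arc the loop group cocycle acquires endpoint terms. At a matched endpoint these cancel, because the matching is isometric.

We consider the Virasoro cocycle and show that a similar cancellation is *necessary*. The endpoint value of a diffeomorphism is the logarithm of its derivative, and the endpoint term is a quadratic form proportional to $c$ (§3). The matching datum is modular time, which dilates both ends of a bicoloured algebra at the same rate. The two endpoint terms must then cancel (§4). In §5 we transfer this obstruction to the lattice.

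Proposition 3.1 is a rigorous counterpart of Kitaev's edge energy current [Ki] and of the boost anomaly of entanglement entropy [CDIP, IW]. It is close in spirit to the modular commutator [KSKA]. Hellerman, Orlando and Watanabe [HOW] argued physically that this anomaly forbids local tensor factorization. Connes cocycles of diffeomorphisms were studied by Hollands [Ho].

## 2. Standard facts

All Hilbert spaces are separable. A *weight* is normal, faithful and semifinite. An *expectation* is a faithful normal conditional expectation.

### Conformal nets

A conformal net $A$ on $S^1=\mathbb R\cup\{\infty\}$ is local, irreducible, diffeomorphism covariant and of positive energy. It has a vacuum $\Omega$ and a central charge $c$. The trivial net $\mathbb C$, with $c=0$, is allowed. *Strong additivity* means $A(I_1\cup I_2)=A(I_1)\vee A(I_2)$ for adjacent closed intervals. We use the following facts [GF, FH].

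**(N1)** We have $A(I)'=A(I')$, where $I'$ is the complementary interval. The vector $\Omega$ is cyclic and separating for $A(I)$. If $A$ is nontrivial, $A(I)$ is a type III factor. A unitary representing a diffeomorphism supported in $I$ lies in $A(I)$.

**(N2)** Each smooth real vector field $v$ gives a self-adjoint operator $T(v)$, and $e^{itT(v)}$ represents the flow of $v$. These operators have a common core containing $\Omega$, on which $T$ is linear, and $\langle\Omega,T(v)\Omega\rangle=0$. If $V$ represents a diffeomorphism $g$ equal to the identity near $\infty$, then
$$VT(v)V^*=T(g_*v)+\beta(g,v),\qquad \beta(g,v)=-\frac{c}{24\pi}\int\Big(\frac{g'''}{g'}-\frac32\Big(\frac{g''}{g'}\Big)^2\Big)v\,dx .$$

**(N3)** Let $I=[-1,1]$ and $f(x)=\pi(1-x^2)$. The modular operator of $(A(I),\Omega)$ is $\Delta=e^{-T(f)}$. The modular conjugation $\mathcal J$ satisfies $\mathcal JA(K)\mathcal J=A(K^{-1})$, where $K^{-1}=\{1/x:x\in K\}$.

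**(N4)** The even part of $\mathrm{Fer}(n)$ is a strongly additive conformal net with $c=n/2$. Indeed, it is a finite-index extension of $\mathrm{Vir}_{1/2}^{\otimes n}$, so it is completely rational [KL, Lo].

### Modular theory

See [Ta, Ch. VIII–IX].

**(M1)** Connes cocycles $[D\psi:D\varphi]_t$ satisfy the chain rule, and $\sigma^\psi_t=\operatorname{Ad}[D\psi:D\varphi]_t\circ\sigma_t^\varphi$. Every strongly continuous unitary $\sigma^\varphi$-cocycle comes from a unique weight $\psi$. On a factor, weights with the same modular group are proportional. For $\lambda>0$, an automorphism $\alpha$ and a unitary $r$,
$$[D(\lambda\psi):D\psi]_t=\lambda^{it},\qquad [D\varphi(r^*\cdot r):D\varphi]_t=r\,\sigma_t^\varphi(r^*),$$
$$\alpha([D\psi:D\varphi]_t)=[D(\psi\circ\alpha^{-1}):D(\varphi\circ\alpha^{-1})]_t .$$

**(M2)** Let $\omega$ be the state of a cyclic separating unit vector $\Omega$, and let $\varphi$ be a faithful normal state. Then $\Delta_{\varphi,\omega}^{it}=[D\varphi:D\omega]_t\Delta^{it}$ and $\|\Delta_{\varphi,\omega}^{1/2}\Omega\|=1$.

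**(M3)** Let $E:M\to R$ be an expectation and $\varphi=\varphi\circ E$ a faithful normal state. Then $\sigma^\varphi$ restricts to the modular group of $\varphi|_R$. Let $\xi$ represent $\varphi$ in the positive cone of a standard form of $M$. The projection $e$ onto $\overline{R\xi}$ commutes with $R$ and $\mathcal J$, and $exe=E(x)e$ for $x\in M$.

### Graded algebras

Write $X^{\rm ev}$ for the even part, $X^\natural$ for the graded commutant and $\hat\otimes$ for the graded spatial tensor product. An even faithful normal state $\rho$ on $X$ defines an expectation $X\hat\otimes Y\to Y$ by $xy\mapsto\rho(x)y$. It commutes with the grading, and we call it *slicing out $X$*. If $X\subset B(\mathcal H)$ is a grading-invariant type I factor, then $B(\mathcal H)=X\hat\otimes X^\natural$.

## 3. The endpoint term

Let $I$ and $f$ be as in (N3), let $M=A(I)$, and let $\omega$ be the vacuum state on $M$. Choose smooth vector fields $f_+$ and $f_-$ supported in small disjoint neighbourhoods of $1$ and $-1$, with $f_\pm=f$ near $\pm1$. Their flows preserve $I$. So we may define
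$$V_\pm(t)=e^{-itT(f_\pm)},\qquad \alpha_t^\pm=\operatorname{Ad}V_\pm(t)|_M .$$
These two flows on $M$ commute. Each dilates one end of $I$.

**Proposition 3.1.** *There is a weight $\psi$ on $M$ such that*
$$\sigma_t^\psi=\alpha_t^+\alpha_t^-,\qquad \psi\circ\alpha_t^\pm=e^{\pm\pi ct/12}\,\psi .$$

*Proof.* **Step 1: cocycles.** For a vector field $k$ supported in the interior of $I$ or of $I'$, put
$$w_t(k)=e^{-itT(f+k)}e^{itT(f)}.$$
If $k$ is supported in $I$, the flows of $f+k$ and $f$ agree on $I'$, so $w_t(k)\in M$ by (N1). If $k$ is supported in $I'$, then likewise $w_t(k)\in M'$. In both cases $w_{t+s}(k)=w_t(k)\Delta^{it}w_s(k)\Delta^{-it}$.

For $k$ supported in the interior of $I$ and $k'$ in the interior of $I'$, we have
$$e^{-itT(f+k+k')}=w_t(k)\,w_t(k')\,\Delta^{it}.\tag{1}$$
Indeed, the right side is a strongly continuous unitary group, by the cocycle identities and because $M$ commutes with $M'$. On the common core its derivative at $0$ is $-iT(f+k+k')$.

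**Step 2: the weight.** Let $h=f-f_+-f_-$ on $I$, and $h=0$ on $I'$. This field is smooth and supported in the interior of $I$. Define $\psi$ by
$$[D\psi:D\omega]_t=w_t(-h).$$
Then $\sigma_t^\psi=\operatorname{Ad}e^{-itT(f-h)}|_M$. By (N1), diffeomorphisms that agree on $I$ act in the same way on $M$. Since $f-h=f_++f_-$ on $I$, we get $\sigma^\psi_t=\alpha_t^+\alpha_t^-$.

As $\alpha^+_s$ commutes with $\sigma^\psi$, (M1) gives $\psi\circ\alpha_s^+=e^{\kappa(s)}\psi$ for an additive function $\kappa:\mathbb R\to\mathbb R$.

**Step 3: an inequality.** Fix $s$. Let $g_s$ be the time-$s$ flow of $-f_+$, and put $b(s)=\beta(g_s,h)$. Near $1$ the map $g_s$ agrees with the flow of $-f$, and near $-1$ it is the identity. Therefore
$$(g_s)_*f=f+k+k',$$
with $k$ and $k'$ supported in the interiors of $I$ and $I'$. On $I$ the field $f-h=f_++f_-$ is $g_s$-invariant, and on $I'$ we have $h=0$. Therefore
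$$(g_s)_*(f-h)=f-h+k'.$$
By (N2) and (1),
$$\alpha_s^+(w_t(-h))=e^{itb(s)}\,e^{-itT(f-h+k')}\,e^{itT(f+k+k')}=e^{itb(s)}\,w_t(-h)\,w_t(k)^*.$$
Put $\varphi=\omega\circ\alpha^+_{-s}$. By (M1), the left side also equals
$$e^{-it\kappa(s)}\,w_t(-h)\,[D\varphi:D\omega]_t^* .$$
Hence $[D\varphi:D\omega]_t=e^{-it(\kappa(s)+b(s))}w_t(k)$. By (M2),
$$\Delta_{\varphi,\omega}=e^{-\kappa(s)-b(s)}\,e^{-T(f+k)}.$$
Now (M2) and Jensen's inequality give
$$e^{\kappa(s)+b(s)}=\|e^{-T(f+k)/2}\Omega\|^2\geq e^{-\langle\Omega,T(f+k)\Omega\rangle}=1 .$$
So $\kappa(s)\geq-b(s)$ for every real $s$.

**Step 4: evaluation.** The function $b$ is smooth and $b(0)=0$. By additivity,
$$\kappa(s)=n\kappa(s/n)\geq-n\,b(s/n)\longrightarrow-s\,b'(0).$$
Applying this to $-s$ as well gives $\kappa(s)=-s\,b'(0)$.

We have $f'''=0$, $f(1)=f_+(1)=0$ and $f'(1)=f_+'(1)=-2\pi$. Integration by parts therefore leaves only an endpoint term:
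$$b'(0)=\frac{c}{24\pi}\int_{-1}^1f_+'''\,(f-f_+)\,dx=\frac{c}{24\pi}\Big(-f'(1)^2+\tfrac12f'(1)^2\Big)=-\frac{\pi c}{12}.$$
This proves the formula for $\alpha^+$. The formula for $\alpha^-$ follows from $\psi\circ\sigma^\psi_t=\psi$. ∎

## 4. The matching condition

A modular flow preserves its own weight. The next lemma extends this to the part of a modular flow that acts on a subalgebra with expectation.

**Lemma 4.1.** *Let $E:M\to R$ be an expectation on a nonzero von Neumann algebra, and let $\psi$ be a weight on $M$. Suppose a one-parameter group of automorphisms $\alpha_t$ satisfies:*

- (a) $\alpha_t\circ E=E\circ\alpha_t$;
- (b) $\alpha_t=\sigma_t^\psi$ *on* $R$;
- (c) $\alpha_t=\mathrm{id}$ *on* $R'\cap M$;
- (d) $\psi\circ\alpha_t=e^{\kappa t}\psi$.

*Then $\kappa=0$.*

*Proof.* Choose a faithful normal state $\varphi=\varphi\circ E$. Put $\sigma=\sigma^\varphi$ and $u_t=[D\psi:D\varphi]_t$. Since $u_t\to1$ strongly, $y=E(u_t)$ is nonzero for all small $t$. Fix such a $t$.

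Let $\theta=\alpha_t\sigma_{-t}|_R$, an automorphism of $R$. By (b), $u_tx=\theta(x)u_t$ for $x\in R$. Applying $E$ gives $yx=\theta(x)y$. It follows that $y^*y$ and $yy^*$ are central in $R$. The polar part $r\in R$ of $y$ satisfies $rx=\theta(x)r$. The projections $r^*r$ and $rr^*$ are central and equivalent, so they are equal. Call this nonzero projection $p$.

The projection $p$ is fixed by $\sigma$, by $\alpha$ because of (c), and by $\sigma^\psi$ because of (b). So all the data restrict to $Rp\subset pMp$, with cocycle $u_tp$. We may therefore assume that $r$ is unitary.

Then $\alpha_t=\operatorname{Ad}r\circ\sigma_t$ on $R$, and $u_t=lr$ with $l\in R'\cap M$. By (a) and (c), respectively,
$$\varphi\circ\alpha_t^{-1}=\varphi(r^*\cdot r),\qquad \alpha_t(u_t)=l\,r\sigma_t(r)r^* .$$
Using (d) and (M1),
$$e^{-i\kappa t^2}u_t=[D(\psi\circ\alpha_t^{-1}):D\varphi]_t=\alpha_t(u_t)\;r\sigma_t(r^*)=lr=u_t .$$
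Thus $e^{-i\kappa t^2}=1$ for all small $t$, and $\kappa=0$. ∎

Let an interval $K$ lie in the interior of an interval $\hat K$. The closures $K_1,K_2$ of the two components of $\hat K\setminus K$, in either order, are the *flanks* of $K$.

**Theorem 4.2 (matching condition).** *Let $A$ and $B$ be strongly additive conformal nets. Let $A(\hat K)\bar\otimes B(\hat K)$ act normally and unitally on a nonzero Hilbert space, and put*
$$M=(A(K)\bar\otimes B(K))'.$$
*Suppose $M$ has an expectation onto a subalgebra $R$ that contains $A(K_2)\bar\otimes B(K_1)$ and commutes with $A(K_1)\bar\otimes B(K_2)$. Then $c_A=c_B$.*

Thus $R$ is a bicoloured algebra, with one end in $A$ and the opposite end in $B$.

*Proof.* We may assume that one of the nets is nontrivial. All nonzero normal representations of a type III factor on separable spaces are unitarily equivalent. So we may work in the vacuum representation.

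By Möbius covariance, take $K'=I=[-1,1]$. Then $M=A(I)\bar\otimes B(I)$ is in standard form, and the flanks are subintervals of $I$ at its two ends. Exchanging both $A\leftrightarrow B$ and $K_1\leftrightarrow K_2$ if necessary, assume $1\in K_2$ and $-1\in K_1$.

Choose $f_+$ supported in $K_2\cup K_2^{-1}$ and $f_-$ supported in $K_1\cup K_1^{-1}$. Let $\psi=\psi_A\otimes\psi_B$ be given by Proposition 3.1, and put
$$V(t)=V_+^A(t)\otimes V_-^B(t),\qquad \tilde V(t)=V^A_-(t)\otimes V_+^B(t),\qquad \alpha_t=\operatorname{Ad}V(t)|_M .$$
Then $\sigma_t^\psi=\operatorname{Ad}(V(t)\tilde V(t))|_M$ and
$$\psi\circ\alpha_t=e^{\pi(c_A-c_B)t/12}\,\psi .$$
Strong additivity and (N3) give
$$V(t)\in R\vee\mathcal JR\mathcal J,\qquad \tilde V(t)\in\big(A(K_1)\bar\otimes B(K_2)\big)\vee M'\subset R'.$$

We check the remaining hypotheses of Lemma 4.1. The second inclusion gives (b). The first gives (c), since $\mathcal JR\mathcal J\subset M'$. It also shows that $V(t)$ commutes with the projection $e$ of (M3). Hence
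$$E(\alpha_t(x))e=e\,\alpha_t(x)\,e=V(t)\,exe\,V(t)^*=\alpha_t(E(x))e .$$
The range of $e$ contains a separating vector for $M$, so (a) holds. Lemma 4.1 gives $c_A=c_B$. ∎

**Corollary 4.3.** *Let $F=\mathrm{Fer}(n)$ with $n\ge1$. Suppose $F(\hat K)$ has a normal unital graded action on a nonzero graded Hilbert space. Then $(F(K)')^{\rm ev}$ has no expectation onto a subalgebra that contains $F(K_2)^{\rm ev}$ and commutes with $F(K_1)^{\rm ev}$.*

*Proof.* Put $A=F^{\rm ev}$. A normalized real fermion field supported in $K$ is an odd self-adjoint unitary $w\in F(K)$. It normalizes $A(K)$, and together they generate $F(K)$. Averaging over $\operatorname{Ad}w$ and then over the grading gives expectations
$$A(K)'\to F(K)'\to(F(K)')^{\rm ev}.$$
If a further expectation as in the statement existed, Theorem 4.2 with $B$ trivial would give $c_A=0$. This contradicts (N4). ∎

## 5. Proof of Theorem A

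### Triples

A *triple* $\mathsf T=(\mathfrak k,G,Q)$ consists of a Hilbert space $\mathfrak k$, a projection-valued measure $G$ on $S^1$, and a projection $Q$ on $\mathfrak k$. Let $\mathcal F$ be the irreducible Fock representation of $\mathrm{CAR}(\mathfrak k)$ given by the gauge-invariant quasi-free state
$$\omega_Q(a^*(u)a(v))=\langle v,Qu\rangle .$$
Let $\mathcal M(J)\subset B(\mathcal F)$ be the von Neumann algebra generated by the $a(u)$ with $u\in G(J)\mathfrak k$. Algebras of disjoint arcs graded commute. Direct sums of triples correspond to graded tensor products.

We need three kinds of triples.

- A triple is *degenerate* if $Q$ commutes with $G$. Then every finite partition of $S^1$ into arcs $J$ splits $B(\mathcal F)$ as a graded tensor product of the type I factors $\mathcal M(J)$.
- The *Hardy triple* $\mathsf H_m$ is $L^2(S^1)\otimes\mathbb C^m$, with the measure given by multiplication and the projection onto nonnegative Fourier modes. Its algebras form the net $\mathrm{Fer}(2m)$ [Wa], for one of the two orientations of the circle. The orientation will not matter.
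- A *lattice triple* is $\mathsf T_P=(\ell^2\Lambda,G,P)$. Here $G$ is the spectral measure of $z$, and $P$ is a projection with $|P_{xy}|\le C_k(1+|x-y|)^{-k}$ for all $k$.

Write $\mathsf T\to\mathsf T'$ if the following holds. For every $\delta>0$, after adding degenerate triples to both sides, there is a graded isomorphism $B(\mathcal F)\to B(\mathcal F')$ that carries the algebra of each arc $J$ into the algebra of $J^\delta$. This relation is transitive and compatible with direct sums. We write $0$ for the triple with $\mathfrak k=0$.

Below, HS means Hilbert–Schmidt. Call two measures $G,\tilde G$ on $\mathfrak k$ *close* if $G(J_1)\tilde G(J_2)$ is HS for all disjoint closed arcs $J_1,J_2$. This condition is symmetric.

**Lemma 5.1.** *If $G$ and $\tilde G$ are close, then $(\mathfrak k,G,Q)\to(\mathfrak k,\tilde G,Q)$.*

*Proof.* We use a one-particle version of the swap trick of [ANW]. Give $\mathfrak k\oplus\mathfrak k=\mathfrak k\otimes\mathbb C^2$ the measure $\hat G=G\oplus\tilde G$, and let $\tau$ be the flip of $\mathbb C^2$. Divide the circle into an even number of half-open arcs $D_j$ of equal length $\ell<\delta/4$. Put
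$$p_j=G(D_j)\otimes\tfrac12(1-\tau),\qquad q_j=\hat G(D_j^{\ell/3}).$$
The $p_j$ are mutually orthogonal projections, and $\prod_j(1-2p_j)=1\otimes\tau$.

By closeness, $(1-q_j)p_j$ is HS. So $a_j=q_jp_jq_j$ differs from $p_j$ by an HS operator, and $a_j-a_j^2$ is HS. Let $p_j'=1_{(1/2,1]}(a_j)$, so that $p'_j\le q_j$. Since $|1_{(1/2,1]}(\lambda)-\lambda|\le2\lambda(1-\lambda)$ on $[0,1]$, the difference $p_j'-p_j$ is HS. Hence the unitary
$$W=\prod_{j\text{ even}}(1-2p_j')\prod_{j\text{ odd}}(1-2p_j')$$
differs from $1\otimes\tau$ by an HS operator.

Within each of the two products, the factors are supported in disjoint arcs of length less than $2\ell$. Therefore $W\hat G(J)W^*\le\hat G(J^\delta)$ for all arcs $J$. Moreover, $W(Q\oplus0)W^*-(0\oplus Q)$ is HS.

By the Shale–Stinespring criterion [SS], Fock representations whose projections differ by an HS operator are unitarily equivalent. So $a(u)\mapsto a(Wu)$ extends to a graded isomorphism from $B(\mathcal F_{Q\oplus0})$ to $B(\mathcal F_{0\oplus Q})$ with the required locality. The added triples $(\mathfrak k,\tilde G,0)$ and $(\mathfrak k,G,0)$ are degenerate. ∎

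**Lemma 5.2.** *Let $\mathsf T_P$ be a lattice triple.*

1. *We have $0\to\mathsf T_P\oplus\mathsf T_{1-P}$.*
2. *The operators $PzP$ and $(1-P)z(1-P)$ are Fredholm on $\operatorname{ran}P$ and $\ker P$, with opposite indices. If $\operatorname{ind}(PzP)=-m\le0$, then $\mathsf T_P\to\mathsf H_m$.*

*Proof.* (1) The self-adjoint unitary $U=P\otimes1+(1-P)\otimes\tau$ conjugates $1\oplus0$ to $P\oplus(1-P)$. So the measure $U(G\oplus G)U$ commutes with $P\oplus(1-P)$.

Points $x,y$ with directions in two fixed disjoint closed arcs satisfy $|x-y|\ge\epsilon(|x|+|y|)$ for some $\epsilon>0$. The decay of $P$ therefore makes $G(J_1)PG(J_2)$ HS. Thus $U(G\oplus G)U$ is close to $G\oplus G$, and Lemma 5.1 applies.

(2) *Schatten estimates.* Let $\rho$ be multiplication by $(1+|x|)^{-1}$. It lies in the Schatten class $\mathcal L^4$. We have
$$|z(x)-z(y)|\le C\,\frac{1+|x-y|}{1+|x|}.$$
By the Schur test, $\rho^{-1}[P,z]$ and $\rho^{-2}[[P,z],z]$ are bounded. So $[P,z]\in\mathcal L^4$, and $[[P,z],z]$ is HS.

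Put $Y_+=PzP$, $Y_-=(1-P)z(1-P)$ and $Y=Y_++Y_-$. Then $Y=z+d$, where $d=[P,z](2P-1)\in\mathcal L^4$. Hence
$$z^2-2zY+Y^2=[d,z]+d^2=[[P,z],z](2P-1)+2[P,z]^2+d^2\tag{2}$$
is HS.

*A second angular coordinate.* The operator $P-Y_+^*Y_+=Pz^*(1-P)zP$ is HS, and so is $P-Y_+Y_+^*$. The same holds for $Y_-$ on $\ker P$. So $Y_\pm$ are Fredholm and differ from their polar parts by HS operators. Their indices sum to zero, because $Y-z$ is compact.

Adding finite-rank operators to the polar parts gives isometries $S_+$ of $\operatorname{ran}P$ and $S_-$ of $\ker P$ such that $S_+-Y_+$ and $S_-^*-Y_-$ are HS. Each has cokernel of dimension $m$. Let $v$ be a partial isometry from $\ker S_-^*\subset\ker P$ onto $\ker S_+^*\subset\operatorname{ran}P$. Then
$$\tilde z=(S_+\oplus S_-^*)+v$$
is unitary, and $\tilde z-Y$ is HS. Let $\tilde G$ be its spectral measure.

By the Wold decompositions of $S_\pm$, the operator $\tilde z$ is the direct sum of a bilateral shift of multiplicity $m$ and a unitary commuting with $P$. On the first summand, $P$ projects onto the nonnegative half. Thus $(\ell^2\Lambda,\tilde G,P)$ is the sum of $\mathsf H_m$ and a degenerate triple.

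*The two coordinates are close.* Let $J_1,J_2$ be disjoint closed arcs. Consider the map
$$\mathcal S(X)=zX-X\tilde z$$
on bounded operators from $\operatorname{ran}\tilde G(J_2)$ to $\operatorname{ran}G(J_1)$. The restrictions of $z$ and $\tilde z$ to these spaces have disjoint spectra. By Rosenblum's theorem [Ro], $\mathcal S$ is invertible. Its inverse is a contour integral of $X\mapsto(z-\lambda)^{-1}X(\tilde z-\lambda)^{-1}$, so it preserves the HS class. By (2),
$$\mathcal S^2\big(G(J_1)\tilde G(J_2)\big)=G(J_1)\,(z^2-2z\tilde z+\tilde z^2)\,\tilde G(J_2)$$
is HS. Hence $G(J_1)\tilde G(J_2)$ is HS, and Lemma 5.1 finishes the proof. ∎

**Lemma 5.3.** *If $0\to\mathsf H_m$, then $m=0$.*

*Proof.* Suppose $m\ge1$, and put $F=\mathrm{Fer}(2m)$. Divide the circle into three equal half-open arcs $C_1,C_2,C_3$, and take $\delta=1/10$.

After adding a degenerate triple to $\mathsf H_m$, its algebras are
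$$\mathcal M(J)=F(J)\hat\otimes\mathcal N(J),$$
where each $\mathcal N(J)$ is a type I factor. The hypothesis gives a decomposition into grading-invariant type I factors,
$$B(\mathcal F)=X_1\hat\otimes X_2\hat\otimes X_3,\qquad X_a\subset\mathcal M(C_a^\delta).$$

Put $K=C_3^\delta$ and $\hat K=C_3^{2\delta}$. For $a=1,2$, let $K_a$ be the flank inside $C_a$, and let $L_a$ be the closed half of $K$ adjacent to $K_a$. Then $L_1\cup K_1$ is disjoint from $C_2^\delta$, and $L_2\cup K_2$ is disjoint from $C_1^\delta$. Hence
$$\mathcal M(L_1\cup K_1)\subset X_2^\natural,\qquad \mathcal M(L_2\cup K_2)\subset X_1^\natural.\tag{3}$$

Let $N=(\mathcal M(K)')^{\rm ev}$. Since $F(K)\subset\mathcal N(K)^\natural$, slicing out $\mathcal N(K)$ restricts to an expectation $(F(K)')^{\rm ev}\to N$.

Let $E:B(\mathcal F)\to X_1^\natural$ slice out $X_1$. We claim that $E(N)\subset N\cap X_2$. Take $x\in N$.

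- Since $X_3\subset\mathcal M(K)$, we have $x\in X_3^\natural=X_1\hat\otimes X_2$. So $E(x)$ is an even element of $X_2$.
- By the first inclusion in (3), $E(x)$ commutes with $\mathcal M(L_1)$.
- The algebra $\mathcal M(L_2)$ commutes with $x$ and lies in the range of $E$. So it commutes with $E(x)$.

As $\mathcal M(L_1)$ and $\mathcal M(L_2)$ generate $\mathcal M(K)$, the claim follows.

Thus $E$ restricts to an expectation from $N$ onto $R=N\cap X_2$. The algebra $F(K_2)^{\rm ev}$ lies in $N$ and is fixed by $E$, so it lies in $R$. By (3), $R$ commutes with $F(K_1)$. The composite expectation $(F(K)')^{\rm ev}\to N\to R$ contradicts Corollary 4.3. ∎

### Conclusion of the proof

Let $\omega,\omega'$ satisfy $(*)$, with Majorana projections $P,Q$. Their doubles also satisfy $(*)$. If $c_1,c_2$ are the Majorana fields of the two copies, set
$$a^*(u)=\big(c_1(u)+ic_2(u)\big)/\sqrt2 .$$
This on-site substitution identifies the doubled states with the gauge-invariant states $\omega_P$ and $\omega_Q$.

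An on-site automorphism turns each ancilla state into a Fock product state, whose triple is degenerate. So $(*)$ gives $\mathsf T_Q\to\mathsf T_P$.

The lattice triple $\mathsf T_P\oplus\mathsf T_{1-Q}$ has index $\nu(\omega)-\nu(\omega')$. Reflecting the plane preserves $(*)$ and reverses all indices. We may therefore assume that this index is $-m\le0$. By Lemma 5.2,
$$0\;\to\;\mathsf T_Q\oplus\mathsf T_{1-Q}\;\to\;\mathsf T_P\oplus\mathsf T_{1-Q}\;\to\;\mathsf H_m .$$
Lemma 5.3 gives $m=0$, so $\nu(\omega)=\nu(\omega')$. The statement about infinite order follows because $\nu$ is additive under stacking. ∎

## 6. Proofs of Theorems B, C and D

### Theorem B

Put $F=\mathrm{Fer}(n)$. An equivalence with the trivial net includes a defect from $F$ to $\mathbb C$ and a defect from $\mathbb C$ to $F$. It also includes an invertible sector between their composite and the identity defect of $F$ [DH, §6]. We use only the following consequences of the definitions in [BDH3], read in the graded setting of [DH].

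First, composition over the trivial net is the graded spatial tensor product. So the composite defect assigns an algebra $L\hat\otimes R$ to the upper half circle. The algebras $F(J)$ of its left quarter map into $L$, and those of its right quarter map into $R$.

Second, the sector is a nonzero graded Hilbert space. It carries compatible normal actions of $L\hat\otimes R$ and of $F(J)$ for all intervals $J$ avoiding the top point. Invertibility implies that $L\hat\otimes R$ acts faithfully and equals $F(K)^\natural$, where $K$ is the lower half circle.

Let $K_1,K_2$ be short flanks of $K$ on the left and on the right. Slicing out $L$ gives an expectation
$$(F(K)')^{\rm ev}=(L\hat\otimes R)^{\rm ev}\to R^{\rm ev}.$$
Its range contains $F(K_2)^{\rm ev}$ and commutes with $F(K_1)^{\rm ev}$. This contradicts Corollary 4.3. ∎

The fermion nets are invertible [DH, §6], so it also follows that they are pairwise inequivalent.

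### Theorem C

Let $D$ be a finite defect between $A$ and $B$. As in [BDH5], defects are semisimple, so we may assume that $D$ is irreducible.

Divide the circle counterclockwise into the top, left, bottom and right quarters $I_1,I_2,I_3,I_4$. We use [BDH3, Prop. 3.18], as recalled in [BDH5, §1.1]. It says that on the vacuum sector of $D$ the tensor products below act normally, and that
$$D(I_1)\bar\otimes D(I_3)\subset\big(A(I_2)\bar\otimes B(I_4)\big)'$$
is a subfactor of finite index. It therefore has an expectation. Slicing out $D(I_3)$ gives an expectation onto $R=D(I_1)$.

Enlarge $I_2$ and $I_4$ slightly, by the same amount, to $\hat I_2$ and $\hat I_4$. Choose diffeomorphisms supported inside the two coloured halves that carry $\hat I_j$ onto $I_j$. They are implemented by local unitaries of $A$ and $B$. Conjugating by these unitaries shows that $A(\hat I_2)\bar\otimes B(\hat I_4)$ also acts normally.

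The algebra $R$ contains the $A$-algebra of the flank preceding $I_2$ and the $B$-algebra of the flank following $I_4$. It commutes with the algebras of the other two flanks, which lie in $D(I_3)$. Identifying $I_2$ with $I_4$ by a rotation, Theorem 4.2 gives $c_A=c_B$. ∎

In particular, Shah's assumption that his two lattices have equal rank is necessary for a dualizable defect between their nets to exist.

### Theorem D

For integers $a<b$, put
$$\mathfrak S[a,b]=\overline{\bigotimes}_{a\le j<b}B(\ell^2),\qquad \mathfrak C[a,b]=A([a,b])\,\bar\otimes\,\overline{\bigotimes}_{a\le j<b}B(\ell^2).$$
A stable bounded-spread isomorphism identifies the unions of these two families. For some integer $r\geq1$, it gives inclusions of von Neumann algebras
$$\mathfrak S[a,b]\subset\mathfrak C[a-r,b+r],\qquad \mathfrak C[a,b]\subset\mathfrak S[a-r,b+r].$$

Let $E$ slice out all factors of $\mathfrak S$ with $j<0$. Its range is $\mathfrak S_+=\bigcup_b\mathfrak S[0,b]$, and it is faithful and normal on every local algebra.

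Put $n=r+1$ and $M=\mathfrak C[-n,n]$. For $x\in M$,
$$E(x)\in\mathfrak S[0,n+r]\subset\mathfrak C[-r,n+2r].$$
The algebra $\mathfrak C[n,n+2r]$ lies in $\mathfrak S_+$ and commutes with $x$, so it commutes with $E(x)$. Strong additivity and (N1) then give $E(x)\in\mathfrak C[-r,n]$.

Thus $E$ restricts to an expectation from $M$ onto $R=M\cap\mathfrak S_+$. This algebra contains $A([r,n])$ and commutes with $A([-n,-r])$. Finally, $M$ is the commutant of $A([-n,n]')$ in a multiple of the vacuum representation. Theorem 4.2 with $B$ trivial gives $c=0$, a contradiction.

The $k$-th tensor power of the $E_8$ net is strongly additive and has $c=8k$. So its class is nontrivial for every $k\ge1$. ∎
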